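\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}[1]{{\mathbf #1}}
\newcommand{\G}{{\rm Homeo}_0(\Sigma,\mu)}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\hor}{\operatorname{hor}}
\newcommand{\ver}{\operatorname{ver}}
\newcommand{\OPsi}{\overline{\Psi}}

\begin{document}
\title[On entropy and normal subgroups]{On entropy and normal subgroups in groups of area preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a compact connected oriented surface with an area measure $\mu$. We prove that the homeomorphisms of finite topological entropy do not generate $\G$: they all lie in the kernel of a homomorphism onto $\B R^{\B N}/\ell^\infty$. This homomorphism is assembled from $C^0$-continuous quasimorphisms of Gambaudo--Ghys type, which bound the entropy of an arbitrary area preserving homeomorphism from below.

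As applications, we answer a question of Brandenbursky, K\k{e}dra, Marcinkowski and Shelukhin, and we show that a generic area preserving homeomorphism is not a finite product of area preserving homeomorphisms of finite entropy. We also recover the non-simplicity of $\G$ without Floer theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact connected oriented surface, possibly with boundary, and let $\mu$ be the probability measure of an area form. We write $\G$ for the group of $\mu$-preserving homeomorphisms which are supported in the interior of $\Sigma$ and isotopic to the identity. It carries the $C^0$-topology. The topological entropy of $g$ is denoted by $\htop(g)\in[0,\infty]$.

The entropy of a product is not controlled by the entropies of its factors. Every Hamiltonian diffeomorphism of $\Sigma$ is a product of autonomous ones \cite{Ban}, and these have zero entropy \cite{Young}. For $n\geq3$ the group ${\rm Homeo}_0(S^n,\mu)$ is simple \cite{Fathi}, so it too is generated by elements of zero entropy. In dimension two simplicity fails \cite{CGHS,CGHMSS1}. However, the elements used to prove this are infinite twists, which again have zero entropy. One is thus led to ask whether dynamically tame homeomorphisms generate $\G$. A form of this question is posed in \cite{BKMS}. Our main result gives a negative answer, even if tame only means of finite entropy.

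\begin{theorem}\label{T:main}
There is a surjective homomorphism
$$
\Theta\colon\G\to\B R^{\B N}/\ell^\infty
$$
which vanishes on every homeomorphism of finite topological entropy. Moreover:
\begin{enumerate}
\item $\Theta$ vanishes on every $C^0$-limit of a sequence in $\G$ with bounded entropies.
\item Every value of $\Theta$ is attained by a homeomorphism which is supported in a disc and is smooth away from one point.
\end{enumerate}
\end{theorem}

As an abstract group, $\B R^{\B N}/\ell^\infty$ is isomorphic to $\B R$. The coordinates of $\Theta$ are provided by the following result.

\begin{theorem}\label{T:qm}
There are homogeneous quasimorphisms $\OPsi_\varepsilon\colon\G\to\B R$, $\varepsilon>0$, with the following properties.
\begin{enumerate}
\item $\OPsi_\varepsilon$ is $C^0$-continuous and has defect at most $18$.
\item For every $g\in\G$,
$$
|\OPsi_\varepsilon(g)|\leq \frac{\htop(g)}{\log 2}.
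$$
\item For every smooth closed disc $D$ in the interior of $\Sigma$ there are $\varepsilon>0$ and a Hamiltonian diffeomorphism $\varphi$, supported in $D$, such that $\OPsi_\varepsilon(\varphi)>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Quasimorphisms bounded by entropy were first constructed by Brandenbursky and Marcinkowski \cite{BM}. They are defined on diffeomorphisms, and the bound comes from Yomdin's theorem. Some of them extend continuously to homeomorphisms of closed surfaces of positive genus \cite{BKMS}. Continuity alone does not extend the bound, because entropy is not continuous. These extensions also vanish on homeomorphisms supported in a disc, whereas Theorem \ref{T:main} needs property (3) for arbitrarily small discs. Continuous quasimorphisms which detect small discs are known from Floer theory \cite{CGHMSS1,CGHMSS2}, but they are unbounded on twists.
\end{remark}

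\begin{remark}
Several ideas in the proof come from earlier work. Integration over configurations of points is due to Gambaudo and Ghys \cite{GG}. Our integrand is a counting function in the spirit of Bestvina and Fujiwara \cite{BF}. It is defined on actual arcs rather than isotopy classes, following Bowden, Hensel and Webb \cite{BHW}. An area constraint was introduced in this setting by Jia and Webb \cite{JW}; see also \cite{JL}. Lemma \ref{L:nocross} is a relative of Behrstock's inequality \cite{Beh}, and its proof uses the unicorn arcs of \cite{HPW}. Counting nested walls follows Bowditch \cite{Bow}, and the horseshoes of Section \ref{S:entropy} are of the type considered by Kennedy and Yorke \cite{KY}. The use of shrinking discs to approach non-simplicity goes back to Le Roux \cite{LR}. For other relations between entropy and actions on curves, see \cite{BHMMW,BCW}.
\end{remark}

\subsection*{Entropy.}
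Theorem \ref{T:main} shows that infinite entropy can be forced algebraically.

\begin{corollary}
There is $f\in\G$, smooth away from one point, such that
$$
\htop(g_0f^{n_1}g_1\cdots f^{n_r}g_r)=\infty
$$
whenever $g_0,\dots,g_r\in\G$ have finite entropy and $n_1+\dots+n_r\neq0$.\qed
\end{corollary}

Let $G_S\leq\G$ be the subgroup generated by all conjugates of $C^0$-limits of area preserving diffeomorphisms of zero entropy. For closed surfaces of positive genus, it is observed in \cite{BKMS} that $G_S$ contains the commutator subgroup, as well as all elements then known to lie outside of it. Question 1 of \cite{BKMS} asks whether $G_S$ is the whole group. Since $G_S\leq\ker\Theta$, the answer is no.

\begin{corollary}
The quotient $\G/G_S$ surjects onto $\B R^{\B N}/\ell^\infty$.\qed
\end{corollary}

\subsection*{Generic homeomorphisms.}
A generic area preserving homeomorphism has infinite entropy \cite{Gui}. In fact it cannot even be factored into maps of finite entropy.

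\begin{corollary}\label{C:generic}
Let $\Sigma$ be closed and let $\mathcal K\subset\G$ be $\sigma$-compact, for example the set of H\"older elements with H\"older inverse. Then $\mathcal K$ and the elements of finite entropy together generate a meagre subgroup of $\G$.
\end{corollary}

\subsection*{The entropy norm.}
The next statement is the analogue for homeomorphisms of the unboundedness of the entropy norm \cite{BM}.

\begin{corollary}
For every $0\leq h<\infty$, the subgroup of $\G$ generated by the elements of entropy at most $h$ has infinite diameter in the associated word metric.
\end{corollary}

\begin{proof}
On a product of $r$ generators we have $|\OPsi_\varepsilon|\leq r(18+h/\log2)$. The subgroup contains all Hamiltonian diffeomorphisms, in particular the powers of $\varphi$ from Theorem \ref{T:qm}(3).
\end{proof}

\subsection*{Simplicity.}
For the disc and the sphere, $\ker\Theta$ is a non-trivial proper normal subgroup. This gives a proof of the non-simplicity theorems of \cite{CGHS,CGHMSS1} for these surfaces which uses only plane topology and the subadditive ergodic theorem. We do not determine the abelianization of $\G$, and we do not know the answer to the following question.

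\begin{question}
Is every element of $\G$ of finite entropy a product of elements of zero entropy?
\end{question}

\section{Preliminaries}\label{S:prelim}

We may cap off the boundary of $\Sigma$ by discs, extend and renormalize the area form, and extend homeomorphisms by the identity. This does not change their entropy. \emph{From now on $\Sigma$ is closed}, and it carries an auxiliary Riemannian metric.

\subsection*{Quasimorphisms.}
The defect of a function $\psi$ on a group is $\sup_{f,g}|\psi(fg)-\psi(f)-\psi(g)|$, and $\psi$ is a quasimorphism if the defect is finite. In that case the homogenization $\overline\psi(g)=\lim\psi(g^n)/n$ is at bounded distance from $\psi$, has at most twice its defect, and is additive on commuting elements \cite{Cal}. It vanishes on every subgroup on which it is bounded. A homogeneous quasimorphism on a topological group is continuous if it is bounded near the identity \cite{Sht}.

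\subsection*{The flat model.}
Let $(u,s)$ be the coordinates on $\B R^2$. We call the $u$-direction horizontal and the $s$-direction vertical. We use the following consequence of the Poincar\'e--Miranda theorem.

\smallskip\noindent
\emph{Crossing principle. Two paths in $\B R^2$ meet if the $u$-range of the first contains that of the second, and the $s$-range of the second contains that of the first.}
\smallskip

Consider the lattice
$$
\Lambda=\{(m+n\sqrt3,\ m-n\sqrt3)\ |\ m,n\in\B Z\}.
$$
On $\Lambda\setminus\{0\}$ the product $us=m^2-3n^2$ is a non-zero integer. Reduction modulo $3$ shows that it is never $-1$.

Let $O$ be the quotient of $\B R^2$ by the maps $z\mapsto\pm z+w$, $w\in2\Lambda$. It is an oriented sphere with four \emph{cone points}, the images of $\Lambda$. Their complement is denoted by $O^\circ$. Put $\lambda=7+4\sqrt3$. The map $F(u,s)=(\lambda u,\lambda^{-1}s)$ preserves $\Lambda$ and is the identity on $\Lambda/2\Lambda$. It therefore induces a homeomorphism $F$ of $O$ fixing the cone points.

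The \emph{width} and \emph{height} of a path in $O^\circ$ are the lengths of the $u$-range and the $s$-range of any of its lifts. For $r>0$, a path in $O^\circ$ is
\begin{itemize}
\item \emph{$r$-horizontal} if its width is greater than $r$ and its height is less than $2/r$;
\item \emph{$r$-vertical} if its height is greater than $r$ and its width is less than $2/r$.
\end{itemize}
Both conditions are open, and they become weaker as $r$ decreases. The map $F$ takes $r$-horizontal paths to $\lambda r$-horizontal ones, and $r$-vertical paths to $\lambda^{-1}r$-vertical ones.

\begin{lemma}\label{L:flat}
There is $K\geq1$ with the following properties.
\begin{enumerate}
\item For every $r>0$, every path joining two distinct cone points has an $r$-horizontal subpath or a $\frac1{4r}$-vertical subpath.
\item Let $H$ be $r$-horizontal and let $V$ be $r'$-vertical, where $rr'\geq K$. Then $H$ meets $V$, and every path joining two distinct cone points meets $H\cup V$.
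\end{enumerate}
\end{lemma}

\begin{proof}
(1) Pass to a subpath which joins distinct cone points and whose interior lies in $O^\circ$. Up to a translation, its lift joins $0$ to another point of $\Lambda$. The box $|u|\leq\frac{3r}2$, $|s|\leq\frac1{2r}$ contains no non-zero point of $\Lambda$. Stop the lift when it first reaches the boundary of the box, and delete a short initial piece. The result is $r$-horizontal if a vertical side is reached, and $\frac1{4r}$-vertical otherwise.

(2) Choose $R$ such that every closed square of side $R$ contains a point of $2\Lambda$, and put $K_0=\lambda(R+2)^2$. Suppose that $rr'\geq K_0$. After applying a power of $F$ we have $r,r'\geq R+2$. Then the crossing principle applies to a lift of $H$ and a suitable $2\Lambda$-translate of a lift of $V$. So $H$ meets $V$.

Let $K=4K_0^2$ and $rr'\geq K$. By (1), a path joining distinct cone points has a $K_0/r'$-horizontal subpath or an $r'/(4K_0)$-vertical subpath. The former meets $V$ and the latter meets $H$.
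\end{proof}

Fix two disjoint embedded closed squares $Q_0,Q_1\subset O^\circ$ with horizontal and vertical sides of length $\sigma$. Let $Q_j'\subset Q_j$ be the concentric square of side $\sigma/3$. We fix a number $L$ such that:
\begin{itemize}
\item[(L1)] $L>128K^3$ and $L\geq3r_0$, where $r_0$ is the absolute constant of Lemma \ref{L:chiral}.
\item[(L2)] For every horizontal strip of height $\sigma/4$ in $Q_0$ or $Q_1$, every $L$-horizontal path has a subpath which lies in the strip and joins its two vertical sides. The same holds with horizontal and vertical interchanged.
\end{itemize}
Condition (L2) holds for large $L$, because the horizontal and vertical flows on $\B R^2/2\Lambda$ are minimal.

\subsection*{Patterns and walls.}
Fix $\varepsilon>0$ and a finite non-atomic Borel measure $\nu$ on $\Sigma$. A \emph{pattern} is a continuous map $\kappa\colon\Sigma\to O$ such that
\begin{itemize}
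\item $\kappa$ is an orientation preserving homeomorphism from $Y_\kappa=\kappa^{-1}(O^\circ)$ onto $O^\circ$;
\item the preimage of each cone point, called a \emph{hole}, has $\nu$-measure at least $\varepsilon$.
\end{itemize}
Let $X\subset\Sigma^4$ be the space of configurations $x=(x_1,\dots,x_4)$ of distinct points, which we call the marked points. A pattern is \emph{adapted} to $x$ if the marked points lie in the interiors of four different holes. A \emph{marking} at $x$ is an embedded arc in $\Sigma$ containing at least two marked points. The set of markings is denoted by $M_x$.

Given a pattern $\kappa$ and an arc $a$, let $\hor(a)$ be the supremum of those $r$ for which $a$ has a subarc in $Y_\kappa$ with $r$-horizontal image. If there is no such $r$, put $\hor(a)=0$. Define $\ver(a)$ in the same way using vertical paths.

\begin{lemma}\label{L:size}
Let $\kappa$ be adapted to $x$ and let $a,b\in M_x$.
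\begin{enumerate}
\item If $\hor(a)\ver(b)>K$, then there are intersecting subarcs $H\subset a$ and $V\subset b$ in $Y_\kappa$ such that every path joining two different holes meets $H\cup V$. In particular, $\hor(a)\ver(b)\leq K$ if $a\cup b$ is a finite graph with at most one cycle.
\item $\frac14\leq\hor(a)\ver(a)\leq K$.
\item If an arc $e$ is a concatenation of arcs $e_1,\dots,e_k$, then $\hor(e)\leq k\max_i\hor(e_i)$. The same holds for $\ver$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) follows from Lemma \ref{L:flat}(2), since $\kappa$ is injective over $O^\circ$. It implies that $\Sigma\setminus(H\cup V)$ has at least four components. The complement of a graph with at most one cycle has at most two.

Both coordinates of a non-zero vector of $\Lambda$ are non-zero, so $\hor(a)$ and $\ver(a)$ are positive. Now (2) follows from Lemma \ref{L:flat}(1) and from (1) with $b=a$. For (3), if an $r$-horizontal path is cut into $k$ pieces, then one of them is $r/k$-horizontal.
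\end{proof}

A \emph{wall} $W$ at $x$ is a pattern adapted to $x$ together with a sign. A positive wall has the two \emph{sides}
$$
W^-=\{a\in M_x\ |\ \hor(a)>L\},\qquad W^+=\{a\in M_x\ |\ \ver(a)>L\}.
$$
For a negative wall the sides are interchanged. The sides are disjoint by Lemma \ref{L:size}(2). They do not cover $M_x$: by (L2), a marking which misses $\kappa^{-1}(Q_0')$ or $\kappa^{-1}(Q_1')$ lies in neither.

\begin{lemma}\label{L:unicorn}
Let $\alpha,\beta$ be arcs from $x_1$ to $x_2$ with finite intersection. There are arcs $\beta=e_0,\dots,e_n=\alpha$ from $x_1$ to $x_2$ such that each $e_i$ is an initial segment of $\alpha$ followed by a final segment of $\beta$, and each $e_i\cup e_{i+1}$ has at most one cycle.
\end{lemma}

\begin{proof}
Let $x_1=t_0,\dots,t_n=x_2$ be the points of $\alpha\cap\beta$, ordered along $\alpha$. Follow $\beta$ backwards from $x_2$ until it first meets $\alpha[x_1,t_i]$, at a point $y_i$. Put $e_i=\alpha[x_1,y_i]\cup\beta[y_i,x_2]$. Then $e_i\cup e_{i+1}$ lies in the union of the arcs $\alpha[x_1,t_{i+1}]$ and $\beta[y_i,x_2]$. These have no common points other than $y_i$ and possibly $t_{i+1}$.
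\end{proof}

\begin{lemma}\label{L:nocross}
Two walls $W_1,W_2$ at $x$ never cross: one of the four sets $W_1^\pm\cap W_2^\pm$ is empty.
\end{lemma}

\begin{proof}
Write $\hor,\ver$ and $\hor',\ver'$ for the functions of the two patterns. If the walls cross, there are markings $a,b,c,d$ for which all of
$$
\hor(a),\ \hor(d),\ \ver(b),\ \ver(c),\qquad \hor'(a),\ \hor'(c),\ \ver'(b),\ \ver'(d)
$$
exceed $L$. These conditions survive small perturbations and prolongations of the arcs. So we may assume that each of the four arcs is piecewise smooth and contains all marked points, and that $a\cap b$ is finite. By Lemma \ref{L:size}(2), the eight opposite quantities $\ver(a),\dots,\hor'(d)$ are less than $K/L$.

Apply Lemma \ref{L:unicorn} to the subarcs $\alpha\subset a$ and $\beta\subset b$ from $x_1$ to $x_2$. We have $\hor(\beta)<1$ and $\hor(\alpha)\geq L/(4K)\geq1$. Let $e=e_{i+1}$ be the first arc of the sequence with $\hor(e)\geq1$. Then $\ver(e_i)\geq\frac14$, so $\hor(e)\leq4K$ by Lemma \ref{L:size}(1). Thus
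\begin{equation}\label{Eq:middle}
\hor(e)\geq1,\qquad\ver(e)\geq\frac1{16K}.
\end{equation}

Follow $d$ from $x_3$ towards $x_1$ until it first meets $e$. If the meeting point is in the $\alpha$-part of $e$, continue along $e$ to $x_1$. Otherwise continue along $e$ to $x_2$. This gives a marking $e_d$ which is a concatenation of a subarc of $d$ with a subarc of $a$ or of $b$, and $e\cup e_d$ is a tree. Define $e_c$ in the same way.

Suppose that $e_d$ uses $a$. Then $\ver(e_d)\leq2K/L$, so $\hor(e_d)\geq L/(8K)$. By \eqref{Eq:middle} and (L1) we get $\hor(e_d)\ver(e)>K$, contrary to Lemma \ref{L:size}(1). Hence $e_d$ uses $b$. Likewise, if $e_c$ used $b$ we would have $\hor(e)\ver(e_c)>K$. Hence $e_c$ uses $a$.

We now turn to the second pattern. We have $\hor'(e_d)\leq2K/L$, so $\ver'(e_d)\geq L/(8K)$, and Lemma \ref{L:size}(1) gives $\hor'(e)\leq8K^2/L$. The same argument with $e_c$ gives $\ver'(e)\leq8K^2/L$. Thus $\hor'(e)\ver'(e)<\frac14$, which is a contradiction.
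\end{proof}

\subsection*{Chains.}
For walls at $x$, write $W_1\prec W_2$ if $W_1^+\cup W_2^-=M_x$. This implies $W_1^-\subset W_2^-$ and $W_2^+\subset W_1^+$, and $\prec$ is a strict partial order. Consider a chain $W_1\prec\dots\prec W_k$ and a marking $c$. The indices with $c\in W_i^+$ form an initial segment, those with $c\in W_i^-$ form a final segment, and at most one index lies in neither.

The chain \emph{separates} $A\subset M_x$ \emph{from} $B\subset M_x$ if $A\subset W_i^-$ and $B\subset W_i^+$ for all $i$. Let $d_x(A,B)$ be the supremum of the lengths $k\geq0$ of such chains. Let $p_x(A,B)$ be the supremum over chains of positive walls. Then $p_x\leq d_x$, and changing signs shows that $d_x$ is symmetric. We often omit $x$.

\begin{lemma}\label{L:chains}
Let $a,b,c,e\in M_x$.
\begin{enumerate}
\item If $W_1\prec W_2$ separates $a$ from $\{b,c\}$ and $W_3\prec W_4$ separates $\{a,c\}$ from $b$, then $W_1\prec W_4$.
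\item For $\rho=p$ and for $\rho=d$,
$$
\rho(a,\{b,c\})+\rho(\{a,c\},b)-2\leq\rho(a,b)\leq\rho(a,\{b,c\})+\rho(\{a,c\},b)+1.
$$
In particular, $\rho(a,b)\leq\rho(a,c)+\rho(c,b)+1$.
\item $d(a,\{b,e\})\geq\min\{d(a,\{b,c\}),\,d(a,\{c,e\})\}-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A marking outside $W_1^+\cup W_4^-$ would lie in $W_2^-\cap W_3^+$. The other three intersections of sides of $W_2$ and $W_3$ contain $a$, $b$ and $c$. This contradicts Lemma \ref{L:nocross}.

(2) For the upper bound, split a chain according to the position of $c$. For the lower bound, take chains for the two summands. If one of them has length at most $1$, use the other. Otherwise delete the last wall of the first chain and the first wall of the second, and join the remaining parts by (1).

(3) Let $V_1\prec\dots\prec V_k$ separate $a$ from $\{b,c\}$, and let $U_1\prec\dots\prec U_k$ separate $a$ from $\{c,e\}$, where $k\geq2$. We are done if $e\in V_{k-1}^+$ or $b\in U_{k-1}^+$. Otherwise $e\in V_k^-$ and $b\in U_k^-$, so $V_k$ and $U_k$ cross.
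\end{proof}

\subsection*{The main construction.}
We give the space of parametrized arcs the uniform topology. The set of triples $(x,a,b)$ with $a,b\in M_x$ is then a separable metrizable space.

The condition that a given sequence of signed patterns is a chain at $x$ separating $a$ from $b$ is open in this space. Only the relation $\prec$ needs a comment. If $x'$ is close to $x$, some homeomorphism takes $x$ to $x'$ and is supported in small discs about the marked points. It preserves each of the given patterns and maps $M_x$ onto $M_{x'}$. Hence $p$ and $d$ are lower semicontinuous. By the Lindel\"of property we also obtain:
\begin{itemize}
\item[($*$)] there is a countable family of sequences of signed patterns such that, whenever $d_x(a,b)\geq k$, one of them is a chain of length $k$ at $x$ separating $a$ from $b$.
\end{itemize}

For $x\in X$ let $a(x)\in M_x$ be a minimizing geodesic joining a closest pair of marked points, chosen in a Borel way. It contains no other marked point. The next lemma is the reason for the lower bound on the measure of the holes.

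\begin{lemma}\label{L:bounded}
The number $d_x(a,b)$ is finite for all $a,b\in M_x$. For every homeomorphism $g$ of $\Sigma$, not necessarily preserving $\nu$, there is $B$ such that
$$
d_x\big(a(x),f^{-1}a(fx)\big)\leq B
$$
for all $x\in X$ and all homeomorphisms $f$ sufficiently close to $g$.
\end{lemma}

\begin{proof}
Since $L^2>K$, Lemma \ref{L:size}(1) gives $d_x(a,b)=0$ in each of the following cases:
\begin{itemize}
\item[(i)] $a\cap b=\emptyset$, or $a\cup b$ is a finite graph with at most one cycle;
\item[(ii)] $a\cup b$ misses a path joining two marked points;
\item[(iii)] $a\cup b$ lies in a closed disc of measure less than $\varepsilon$.
\end{itemize}
In the last case, every hole meets the complement of the disc, which is path connected.

Suppose that each of $a$ and $b$ joins two marked points and contains no other. We claim that $d$ is bounded near $(x,a,b)$. Choose closed disc neighbourhoods $\Delta_a$ and $\Delta_b$ of these arcs, each missing two marked points. Choose arcs $\hat a,\hat b$ through all four marked points, with finite intersection, which contain markings $a_1\subset\operatorname{int}\Delta_a$ and $b_1\subset\operatorname{int}\Delta_b$ respectively. Lemma \ref{L:unicorn} gives a finite sequence of markings
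$$
a_1,\ \hat a,\ e_n,\ \dots,\ e_0,\ \hat b,\ b_1
$$
in which consecutive terms satisfy (i). If $(x',a',b')$ is close to $(x,a,b)$, move this sequence by a homeomorphism close to the identity which takes $x$ to $x'$. Add $a'$ at the beginning and $b'$ at the end. The two new pairs satisfy (ii), so the claim follows from Lemma \ref{L:chains}(2). Every marking has a subarc of the above kind, and so $d$ is always finite.

Suppose that the second assertion fails. Then there are $f_n\to g$ and $x^n\in X$ along which the distance tends to infinity. We may assume that $x^n\to x\in\Sigma^4$ and that the geodesics $a(x^n)$ and $a(f_nx^n)$ converge uniformly. If $x\in X$, the limits are minimizing geodesics between closest pairs, and we contradict the claim. If $x\notin X$, both $a(x^n)$ and $f_n^{-1}a(f_nx^n)$ shrink to points. They eventually satisfy (i) or (iii), which is again a contradiction.
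\end{proof}

Put $q_x(a,b)=p_x(a,b)-p_x(b,a)$. Let $\nu$ be a probability measure, and let $g$ preserve $\nu$ and the orientation. Define
\begin{equation}\label{Eq:Psi}
\Psi^\nu_\varepsilon(g)=\int_Xq_x\big(a(x),g^{-1}a(gx)\big)\,d\nu^4(x).
\end{equation}
The integrand is Borel and bounded. Since $\kappa\mapsto\kappa\circ g^{-1}$ permutes the patterns, we have
\begin{equation}\label{Eq:equiv}
p_{gx}(ga,gb)=p_x(a,b),\qquad d_{gx}(ga,gb)=d_x(a,b).
\end{equation}
We write $\Psi_\varepsilon=\Psi^\mu_\varepsilon$. Its homogenization is the map $\OPsi_\varepsilon$ of Theorem \ref{T:qm}.

\section{Proofs}

We first prove parts (1) and (3) of Theorem \ref{T:qm}. Part (2) is proved in Section \ref{S:entropy}.

\begin{proof}[Proof of Theorem \ref{T:qm}(1)]
Let $a,b,c\in M_x$. Put $t_a=p(a,\{b,c\})-p(\{b,c\},a)$, and define $t_b,t_c$ similarly. Lemma \ref{L:chains}(2) gives $|q(a,b)-t_a+t_b|\leq3$. Summing cyclically,
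$$
|q(a,b)+q(b,c)-q(a,c)|\leq9.
$$
Apply this to $a(x)$, $g^{-1}a(gx)$ and $(fg)^{-1}a(fgx)$. By \eqref{Eq:equiv}, the middle term is the integrand of $\Psi^\nu_\varepsilon(f)$ at the point $gx$. Since $g$ preserves $\nu$, integration shows that $\Psi^\nu_\varepsilon$ has defect at most $9$. Hence $\OPsi_\varepsilon$ has defect at most $18$. It is bounded near the identity by Lemma \ref{L:bounded}, so it is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:qm}(3)]
Every compactly supported area preserving homeomorphism of an open disc is a uniform limit of compactly supported Hamiltonian diffeomorphisms, see \cite[Section 2]{CGHS}. By continuity, it is enough to find a homeomorphism with the required property.

We use the Oxtoby--Ulam theorem \cite{OU,Fathi}. It concerns two finite Borel measures of equal mass on a compact connected surface, both non-atomic, of full support and vanishing on the boundary. It states that some homeomorphism fixing the boundary pointwise takes one to the other.

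\smallskip\noindent
\emph{The model.} Let $\overline Y$ be obtained from $O$ by replacing each cone point with its circle of directions. The map $F$ extends to $\overline Y$. Embed $\overline Y$ smoothly in the interior of $D$, preserving the orientation. The complement of its interior consists of three discs $B_1,B_2,B_3\subset D$ and a connected subsurface $B_4\supset\Sigma\setminus D$. Let $\kappa\colon\Sigma\to O$ collapse each $B_i$ to the corresponding cone point.

Write $B_i$ as the union of a thin collar of $\partial B_i$ in $\operatorname{int}D$ and a compact connected subsurface $C_i$. Extend $F$ over the collars to a homeomorphism $\phi$ of $\Sigma$ which is the identity on $C=\bigcup C_i$. By the Oxtoby--Ulam theorem we may arrange that $\phi$ preserves the area on the collars. We have $\kappa\circ\phi=F\circ\kappa$.

Let $\nu_0$ be the sum of the flat area on $\overline Y$ and the area on the collars, normalized to have mass one. Put $m=1-\mu(C_2\cup C_3\cup C_4)$. For $0<\eta\leq m/2$ consider the $\phi$-invariant probability measure
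$$
\nu_\eta=\mu|_{C_2\cup C_3\cup C_4}+\frac{m-\eta}{\mu(C_1)}\,\mu|_{C_1}+\eta\,\nu_0.
$$
Fix $\varepsilon>0$ such that $\nu_\eta(C_i)\geq\varepsilon$ for all $i$ and $\eta$. We work with the patterns defined by $\nu_\eta$ and $\varepsilon$.

All measures $\nu_\eta$ are bounded above by a single finite non-atomic measure, and enlarging the measure only adds patterns. Hence Lemma \ref{L:bounded} provides a constant $B$ for $\phi$ which does not depend on $\eta$. Put $a_n=\phi^{-n}a(\phi^nx)$. By Lemma \ref{L:chains}(2) and \eqref{Eq:equiv},
\begin{equation}\label{Eq:crude}
|q_x(a_0,a_n)|\leq(B+1)n\qquad\text{for all }x\in X.
\end{equation}

Now let $x\in X\cap C^4$, so that $\phi x=x$. For any fixed $b\in M_x$, the numbers $q_x(a_0,a_n)$ and $q_x(b,\phi^{-n}b)$ differ by an amount bounded in $n$. If two marked points lie in the same $C_i$, we can take $b\subset C_i$. Then $q_x(a_0,a_n)$ is bounded. In the next two steps we suppose that the marked points lie in four different sets $C_i$.

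\smallskip\noindent
\emph{Positive walls in the forward direction.} Let $\hor,\ver$ be the functions of $\kappa$, and let $W_j$ be the positive wall of $\kappa\circ\phi^j$. Then
$$
W_j^-=\{\hor>L\lambda^{-j}\},\qquad W_j^+=\{\ver>L\lambda^j\}.
$$
Fix $N$ with $\lambda^N>4L^2$. Lemma \ref{L:size}(2) gives $W_j\prec W_{j+N}$. Since $\ver(\phi^{-n}b)=\lambda^n\ver(b)$, every marking $b$ satisfies
\begin{equation}\label{Eq:forward}
p_x(b,\phi^{-n}b)\geq n/N-O(1).
\end{equation}

\smallskip\noindent
\emph{Positive walls in the backward direction.} Consider the horizontal segment from $(0,0)$ to $(1,0)$ followed by the vertical segment to $(1,1)$. It projects to an embedded arc in $O$ joining two cone points, because $\pm(1,1)$ are the only non-zero points of $\Lambda$ in $[-1,1]^2$. Let $\alpha$ be the corresponding arc in $\overline Y$. Its endpoints are fixed by $\phi$. Join them, inside their holes, to the marked points by arcs $Z_1,Z_2$, and put
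$$
b_n=Z_1\cup\phi^{-n}(\alpha)\cup Z_2.
$$
Criterion (ii) in the proof of Lemma \ref{L:bounded} gives $d_x(b_n,\phi^{-n}b_0)=0$. We claim that
\begin{equation}\label{Eq:backward}
p_x(b_n,b_0)=0\qquad\text{for }n\geq0.
\end{equation}

Otherwise some pattern $\kappa'$ adapted to $x$ has $\hor'(b_n)>L$ and $\ver'(b_0)>L$. Removing the vertical segment from $b_n$ leaves two subarcs of $b_0$, and on these $\hor'<K/L$. Removing the horizontal segment from $b_0$ leaves two subarcs of $b_n$, and on these $\ver'<K/L$. By Lemma \ref{L:size}(3) there are arcs $H,V\subset Y_\kappa\cap Y_{\kappa'}$ such that
\begin{itemize}
\item $\kappa(H)$ is a vertical segment and $\kappa'(H)$ is $L/3$-horizontal;
\item $\kappa(V)$ is a horizontal segment and $\kappa'(V)$ is $L/3$-vertical.
\end{itemize}
By Lemma \ref{L:flat}(2), the finite graph $H\cup V$ is connected and separates the marked points from each other. Let $P\subset Y_\kappa\cap Y_{\kappa'}$ be a regular neighbourhood of it.

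For each boundary circle $\gamma$ of $P$, the circles $\kappa(\gamma)$ and $\kappa'(\gamma)$ bound open discs $E$ and $E'$ complementary to $\kappa(P)$ and $\kappa'(P)$. The set $\Sigma\setminus\gamma$ has at most two components. Hence $\kappa^{-1}(E)$ and $\kappa'^{-1}(E')$ are both equal to the component missing $P$. This component contains at most one marked point. So either both $E$ and $E'$ contain exactly one cone point, or neither contains any.

Therefore $\kappa'\circ\kappa^{-1}$ extends from $\kappa(P)$ to an orientation preserving homeomorphism of $O$ permuting the cone points. Since $L/3\geq r_0$, this contradicts Lemma \ref{L:chiral} below and proves \eqref{Eq:backward}.

\smallskip\noindent
\emph{Conclusion.} By \eqref{Eq:forward} and \eqref{Eq:backward}, we have $\liminf q_x(a_0,a_n)/n\geq1/N$ on a subset of $C^4$ of measure at least $\varepsilon^4$. On the rest of $X\cap C^4$ the limit is zero. The complement of $C^4$ has measure at most $4\eta$. Thus \eqref{Eq:crude} and Fatou's lemma give
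$$
\lim_{n\to\infty}\frac{\Psi_\varepsilon^{\nu_\eta}(\phi^n)}n\geq\frac{\varepsilon^4}N-4\eta(B+1).
$$
Fix $\eta$ for which the right-hand side is positive. The measures $\nu_\eta$ and $\mu$ agree outside the interior of $D$. So the Oxtoby--Ulam theorem gives a homeomorphism $k$, supported in $D$, with $k_*\nu_\eta=\mu$. The map $\varphi=k\phi k^{-1}$ preserves $\mu$ and is supported in the interior of $D$.

After a change of variables, $\Psi_\varepsilon(\varphi^n)$ is the integral \eqref{Eq:Psi} for $\nu_\eta$ and $\phi^n$, with $a(x)$ replaced by $k^{-1}a(kx)$. By Lemma \ref{L:bounded} applied to $k$, this replacement changes the integral by an amount bounded in $n$. Hence $\OPsi_\varepsilon(\varphi)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix a point $z$ and a small ball $U_0$ about it, in the interior of the original surface. We construct balls $U_0\supset U_1\supset\cdots$ shrinking to $z$. Given $U_{k-1}$, choose a closed disc $D_k\subset U_{k-1}\setminus\{z\}$, and let $\varepsilon_k,\varphi_k$ be given by Theorem \ref{T:qm}(3) for $D_k$. Put
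$$
\Phi_k=\frac{\OPsi_{\varepsilon_k}}{\max\{1,\OPsi_{\varepsilon_k}(\varphi_k)\}},
$$
so that $0<\Phi_k(\varphi_k)\leq1$. Choose $U_k$ disjoint from $D_k$ and so small that $\Phi_k$ is bounded on the subgroup of elements supported in $U_k$. This is possible by continuity. Then $\Phi_k$ vanishes on this subgroup.

Let $\Theta(g)$ be the class of the sequence $(\Phi_k(g))_k$. The defects of the $\Phi_k$ are at most $18$, so $\Theta$ is a homomorphism. Suppose that $g_n\to g$ and $\htop(g_n)\leq h<\infty$. Theorem \ref{T:qm} gives $|\Phi_k(g)|\leq h/\log2$ for all $k$, so $\Theta(g)=0$. Constant sequences cover the elements of finite entropy.

Let $(t_k)\in\B R^{\B N}$. The maps $\varphi_k$ commute, so we can choose integers $n_k$ inductively such that
$$
|\Phi_k(\varphi_1^{n_1}\cdots\varphi_k^{n_k})-t_k|\leq1.
$$
The discs $D_k$ are disjoint and shrink to $z$. Hence $f=\prod_k\varphi_k^{n_k}$ is an area preserving homeomorphism supported in a disc, and it is smooth away from $z$. It is isotopic to the identity by the Alexander trick. The tail $\prod_{j>k}\varphi_j^{n_j}$ is supported in $U_k$ and commutes with the first $k$ factors. Therefore $|\Phi_k(f)-t_k|\leq1$ for all $k$, and $\Theta(f)$ is the class of $(t_k)$.
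\end{proof}

\begin{proof}[Proof of Corollary \ref{C:generic}]
Write $\mathcal K$ as an increasing union of compact sets $\mathcal K_k$. Choose $m_k\geq1$ with $|\Phi_k|\leq m_k$ on $\mathcal K_k$. The elements $g$ with $\sup_k|\Phi_k(g)|/m_k<\infty$ form a subgroup. It contains $\mathcal K$ and all elements of finite entropy, and it is a countable union of closed sets.

Construct $f$ as above for $t_k=km_k$. The tails of $f$ lie outside this subgroup and converge to the identity. So the subgroup is not open. It therefore has empty interior, and it is meagre.
\end{proof}

It remains to prove the lemma used for \eqref{Eq:backward}. It concerns only the flat model and does not involve $L$.

\begin{lemma}\label{L:chiral}
There is $r_0$ with the following property. Let $\theta$ be an orientation preserving homeomorphism of $O$ permuting the cone points. Then $\theta$ cannot take both a vertical segment in $O^\circ$ to an $r_0$-horizontal path and a horizontal segment in $O^\circ$ to an $r_0$-vertical path.
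\end{lemma}

\begin{proof}
Suppose that such homeomorphisms exist for a sequence $r\to\infty$. Each of them lifts to the double branched cover $\B R^2/2\Lambda$, and then to a homeomorphism $\tilde\theta$ of $\B R^2$. There is a linear map $A$ with $A\Lambda=\Lambda$ and $\det A=1$ such that
$$
\tilde\theta(z+w)=\tilde\theta(z)+Aw\qquad\text{for }w\in2\Lambda.
$$
Let $\rho\in\{r/2,r\}$. By passing to subsegments of the lifts, we find a vertical segment $S$ such that $\tilde\theta S$ has width $\rho$ and height less than $1$. We also find a horizontal segment $T$, independent of $\rho$, such that $\tilde\theta T$ has height $r$ and width less than $1$.

For $w\in2\Lambda$, the segment $S$ meets $T+w$ if and only if $\tilde\theta S$ meets $\tilde\theta T+Aw$. In terms of difference sets,
$$
A(S-T)\cap2\Lambda=(\tilde\theta S-\tilde\theta T)\cap2\Lambda.
$$
The set $\tilde\theta S-\tilde\theta T$ lies in a rectangle of width $\rho+1$ and height $r+1$. By the crossing principle it contains a rectangle of width $\rho-1$ and height $r-1$. So the parallelogram $A(S-T)$ contains all points of $2\Lambda$ in the smaller rectangle, and no point of $2\Lambda$ outside the larger one.

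After translation and rescaling by $1/r$, these parallelograms converge to a rectangle of width $\rho/r$ and height $1$. Indeed, by convexity they eventually contain every compact subset of its interior. If they also contained a point at a definite distance from it, they would contain a ball of definite size outside the larger rectangle, and hence a point of the rescaled lattice there.

The side $A(T)$ is common to the parallelograms for the two values of $\rho$. Its direction therefore tends to the vertical, and the direction of $A(S)$ tends to the horizontal. Thus $A(1,0)=\xi f_2$ and $A(0,1)=\zeta f_1$, where $f_1\to(1,0)$ and $f_2\to(0,1)$. Since $\det A=1$, we have $\xi\zeta\to-1$.

Write $(1,1)=c_1f_1+c_2f_2$, so that $c_1,c_2\to1$. The product of the coordinates of $A^{-1}(1,1)\in\Lambda$ is $c_1c_2/(\xi\zeta)$, which tends to $-1$. This is impossible, since the product is an integer different from $-1$.
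\end{proof}

\section{Entropy}\label{S:entropy}

In this section we prove Theorem \ref{T:qm}(2), with $\nu=\mu$. We show that each step in a chain of walls doubles a certain family of arcs. We then use recurrence to find a long chain joining a wall to its image under a power of $g$.

Let $W$ be a wall with pattern $\kappa$, and let $j\in\{0,1\}$. An arc $J\subset\kappa^{-1}(Q_j)$ is \emph{$W$-active of type $j$} if $\kappa(J)$ has width at least $\sigma/3$ when $W$ is positive, or height at least $\sigma/3$ when $W$ is negative. This notion does not refer to the marked points.

\begin{lemma}\label{L:double}
Suppose that $W_1\prec W_2$ at some $x\in X$. Then every $W_1$-active arc contains $W_2$-active arcs of both types.
\end{lemma}

\begin{proof}
We assume that both walls are positive. For a negative wall, interchange horizontal and vertical in its pattern. Let $\kappa_1,\kappa_2$ be the patterns, and let $J$ be $W_1$-active of type $i$. It contains no marked point. By (L2) and the crossing principle, $\kappa_1(J)$ meets every $L$-vertical path. Hence $J$ meets every marking in $W_1^+$.

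Suppose that $\kappa_2(J)$ misses $Q_j'$ for some $j$. The complement of the arc $J$ and the disjoint closed disc $\kappa_2^{-1}(Q_j')$ is connected, so it contains a marking. This marking is not in $W_2^-$, so it is in $W_1^+$. But it misses $J$, a contradiction. Thus $\kappa_2(J)$ meets both $Q_0'$ and $Q_1'$.

Next, take a marking which misses the disc $\kappa_1^{-1}(Q_i)\supset J$. It is not in $W_1^+$, so it is in $W_2^-$. Hence $\kappa_2(J)$ is disjoint from some $L$-horizontal path. By (L2), this path crosses the top and the bottom strip of height $\sigma/4$ in each square $Q_j$.

Follow $\kappa_2(J)$ from a point of $Q_j'$ towards a point of the other square, until it first reaches $\partial Q_j$. By the crossing principle it cannot arrive at the top or bottom side. So it arrives at a vertical side, and this subpath has width at least $\sigma/3$.
\end{proof}

For $f\in\G$, let $f^{-1}W$ be the wall with pattern $\kappa\circ f$ and the same sign as $W$.

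\begin{lemma}\label{L:horseshoe}
If $W=V_0\prec V_1\prec\dots\prec V_k=f^{-1}W$ at some $x\in X$, then $\htop(f)\geq k\log2$.
\end{lemma}

\begin{proof}
Extend the sequence by $V_{i+k}=f^{-1}V_i$, and let $\kappa_i$ be the pattern of $V_i$. The conclusion of Lemma \ref{L:double} is preserved by $f$, so it holds for all pairs $V_i,V_{i+1}$. By choosing nested active arcs, we find for every $\omega\in\{0,1\}^{kn}$ a point $y_\omega$ such that $\kappa_i(y_\omega)\in Q_{\omega_i}$ for $1\leq i\leq kn$. Put
$$
\delta=\min_{1\leq i\leq k}\operatorname{dist}\big(\kappa_i^{-1}(Q_0),\kappa_i^{-1}(Q_1)\big)>0.
$$
Since $\kappa_{i+kl}=\kappa_i\circ f^l$, the $2^{kn}$ points $y_\omega$ are $(n,\delta)$-separated for $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:qm}(2)]
Let $g$ have finite entropy, and let $B$ be its constant from Lemma \ref{L:bounded}. For $x\in X$ and $n\in\B Z$ put $a_n=g^{-n}a(g^nx)\in M_x$. By \eqref{Eq:equiv} we have $d(a_n,a_{n+1})\leq B$. By Lemma \ref{L:chains}(2), the functions $d(a_0,a_n)+1$ form a subadditive cocycle over the measure preserving action of $g$ on $X$.

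Kingman's theorem \cite{King}, applied to $g$ and $g^{-1}$, gives an invariant function $\ell\geq0$ such that
\begin{equation}\label{Eq:kingman}
\frac{d(a_0,a_n)}n\to\ell,\qquad\frac{d(a_{-n},a_0)}n\to\ell,\qquad\frac{d(a_{-n},a_n)}{2n}\to\ell.
\end{equation}
All three limits hold in $L^1$; the last two follow from the first by invariance of the measure. The first two hold almost everywhere, and the third holds almost everywhere along a subsequence.

Since $|q|\leq d$, we have $|\OPsi_\varepsilon(g)|\leq\int\ell\,d\mu^4$. It thus suffices to show that $\ell\leq\htop(g)/\log2$ almost everywhere. Suppose not. Replacing $g$ by a positive power multiplies both sides by the exponent. So we may assume that
$$
\ell>\max\{1,\ \htop(g)/\log2\}
$$
on a Borel set $E$ of positive measure, on which the pointwise limits above hold.

\smallskip\noindent
\emph{Step 1: walls separating the past from the future.} Fix $x\in E$ and write $(b\,|\,c)=d(a_0,\{b,c\})$. Lemma \ref{L:chains}(2) gives
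$$
(a_j\,|\,a_{j+1})\geq d(a_0,a_j)-B-1=\ell j-o(j).
$$
Iterating Lemma \ref{L:chains}(3) and using $\ell>1$, we get
$$
(a_n\,|\,a_{n'})\geq\inf_{j\geq n}\big[(a_j\,|\,a_{j+1})-(j-n)-1\big]\geq\ell n-o(n),
$$
uniformly in $n'\geq n$. The lower bound in Lemma \ref{L:chains}(2) now yields
\begin{equation}\label{Eq:tail}
\sup_{n'\geq n}d(\{a_0,a_{n'}\},a_n)=o(n).
\end{equation}

Take a large $n$ from the subsequence. Choose a chain $V_1\prec\dots\prec V_k$ from the countable family ($*$) which separates $a_{-n}$ from $a_n$ and has length $k=2\ell n+o(n)$. The indices with $a_0\in V_i^-$ form a final segment of length at least
$$
k-d(a_{-n},a_0)-1=\ell n-o(n).
$$
For $n'\geq n$, the indices with $a_{n'}\in V_i^-$ also form a final segment. By \eqref{Eq:tail} the shorter of the two segments has length $o(n)$, so it is the second one. Hence all but the last $o(n)$ walls have every $a_{n'}$, $n'\geq n$, on their positive side. Symmetrically, all but the first $o(n)$ walls have every $a_{-n'}$, $n'\geq n$, on their negative side.

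Only countably many signed patterns and integers occur here. Therefore there are an integer $N$, signed patterns $W_1,W_2,W_3$ and a Borel set $A\subset E$ of positive measure with the following property. At every $x\in A$ we have $W_1\prec W_2\prec W_3$, and this chain separates $\{a_n\ |\ n\leq-N\}$ from $\{a_n\ |\ n\geq N\}$.

\smallskip\noindent
\emph{Step 2: closing the chain.} By Poincar\'e recurrence, there is $x\in A$ such that $g^tx\in A$ for arbitrarily large $t$. For such $t$, the walls
$$
g^{-t}W_1\prec g^{-t}W_2\prec g^{-t}W_3
$$
form a chain at $x$ which separates $\{a_n\ |\ n\leq t-N\}$ from $\{a_n\ |\ n\geq t+N\}$.

By \eqref{Eq:kingman}, some chain $V_1\prec\dots\prec V_k$ of length $k=\ell(x)t+o(t)$ separates $a_N$ from $a_{t-N}$. Put $m=2N(B+1)+2$. Both $d(a_{-N},a_N)$ and $d(a_{t-N},a_{t+N})$ are at most $m-2$. Hence
$$
a_{-N}\in V_m^-,\qquad a_{t+N}\in V_{k-m+1}^+.
$$

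Apply Lemma \ref{L:chains}(1) to $W_2\prec W_3$ and $V_m\prec V_{m+1}$, with $(a,b,c)=(a_{-N},a_{t-N},a_N)$. Apply it again to $V_{k-m}\prec V_{k-m+1}$ and $g^{-t}W_1\prec g^{-t}W_2$, with $(a,b,c)=(a_N,a_{t+N},a_{t-N})$. We obtain
$$
W_2\prec V_{m+1}\prec\dots\prec V_{k-m}\prec g^{-t}W_2.
$$
Lemma \ref{L:horseshoe} gives
$$
t\,\htop(g)=\htop(g^t)\geq(k-2m)\log2.
$$
Dividing by $t$ and letting $t\to\infty$, we get $\htop(g)\geq\ell(x)\log2$. This contradicts $x\in E$.
\end{proof}

\end{document}
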